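\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\e}{\operatorname{e}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\real}{\operatorname{Re}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\sumstar}{\sideset{}{^*}\sum}

\begin{document}
\title[More than five-eighteenths of the zeros in degree three]{More than five-eighteenths of the zeros of twisted $\GL(3)$ $L$-functions are simple and on the critical line}
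\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The multiplicative large sieve is proved with its asymptotically sharp constant for arbitrary sequences supported on integers without small prime factors, in any interval of length $Q^{2-\eta}$. This allows us to work with $V(s)/L(s)$ itself, where $V$ is a Levinson--Conrey combination of the derivatives of $L$, so that no mollifier has to be chosen. The zeros are counted by the signature of Hermite's form for this quotient. As an application, let $\Pi$ be any cuspidal automorphic representation of $\GL(3)$ over $\mathbb{Q}$, and consider the zeros of $L(s,\Pi\times\chi)$ at height $Q^\tau$, as $\chi$ runs over the primitive characters of conductor about $Q$. We show unconditionally that for every $0<\tau<1$ a proportion at least $(1-\tau)/(4+4\tau)$ of them are on the critical line. For small $\tau$, more than $27.9\%$ are simple and on the critical line.
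\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Critical zeros and mollifiers}
Selberg \cite{selberg} proved that a positive proportion of the zeros of $\zeta$ are on the critical line. Levinson \cite{levinson} obtained one third and Conrey \cite{conrey} two fifths. In their method a combination $V$ of the derivatives of $\zeta$ is multiplied by a Dirichlet polynomial that imitates $1/\zeta$. Pratt, Robles, Zaharescu and Zeindler \cite{przz} imitated $1/V$ instead and passed five twelfths. The first question they leave open is how far such ideas reach among other $L$-functions, and another concerns families of twists.

In degree two a positive proportion is due to Hafner \cite{hafner}. In degree three even the second moment of a single $L$-function is out of reach, and one averages over twists. Conrey, Iwaniec and Soundararajan \cite{cis2} obtained about $0.5\%$ of simple critical zeros in this way. Conrey, Kwan, Lin and Turnage-Butterbaugh \cite{cklt} recently returned to the problem with Levinson's method and new mean value theorems. The mollifier available in this family has exponent at most $\frac16$, for which that method gives about one ninth of the zeros on the line; see also \cite{cfklt}.

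\subsection{Hermitian forms and the large sieve}
A different approach was found by Claude and presented by Alp\"oge and Furman \cite{af}; Lamzouri \cite{lamzouri} gave a second proof. It applies a rank--trace inequality to Weil's Hermitian form, which is built from $\zeta'/\zeta$. This makes Montgomery's argument \cite{montgomery} unconditional and yields more than two thirds of the zeros of $\zeta$.

Suppose that in some family we can evaluate mean squares of Dirichlet polynomials whose length is the conductor to the power $\theta\le1$. The argument of \cite{af} then leads to a proportion of about
\begin{equation}\label{flat}
2-\frac1\theta-\frac\theta3 .
\end{equation}
There are two obstacles to using it in degree three.

The first is arithmetical. One needs mean squares of sums over primes of length almost $Q^2T$, and one needs them with the right constant. The classical large sieve loses a constant factor. The asymptotic large sieve \cite{cis1} does not, but in this range it calls for information on the coefficients twisted by characters of small conductor. For sums over primes this information was drawn from the generalized Riemann hypothesis in \cite{cllr}. Theorem \ref{sieve} below shows that, for an upper bound, no such information is needed.

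The second is that \eqref{flat} is negative for $\theta<0.55$, whereas Levinson's method succeeds as soon as $\theta>\frac12$.

\subsection{Motivation and choice of the form}
Let $\Pi$ be a cuspidal automorphic representation of $\GL_3(\mathbb{A}_{\mathbb{Q}})$ with unitary central character and conductor $N_\Pi$. Fix a smooth function $\Phi\ge0$, not identically zero, with compact support in $(0,\infty)$. We average over primitive characters by
\[
\E\, g(\chi):=\frac1\FF\sum_{(q,N_\Pi)=1}\Phi\Big(\frac qQ\Big)\sumstar_{\chi \bmod q}g(\chi),
\]
where $\FF\asymp Q^2$ is chosen so that $\E\,1=1$. For fixed $0<\tau<1$ set
\[
T:=Q^\tau,\qquad \LL:=3\log(QT),\qquad \NN:=\frac{T\LL}{2\pi},\qquad \theta_\tau:=\frac{2+\tau}{3+3\tau}.
\]
Thus $Q^2T=e^{\theta_\tau\LL}$ and $\frac12<\theta_\tau<\frac23$. Among the zeros $\rho=\beta+i\gamma$ of $L(s,\Pi\times\chi)$ with $T<\gamma\le2T$, let
\begin{itemize}
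\item $N(\chi)$ count all of them, with multiplicity,
\item $N_0(\chi)$ count the distinct ones that have $\beta=\frac12$ and odd order,
\item $N_0^*(\chi)$ count those that have $\beta=\frac12$ and are simple.
\end{itemize}
One has $N(\chi)=\NN+O(T)$ by \cite[Theorem 5.8]{ik}. Put
\[
\kappa(\tau):=\liminf_{Q\to\infty}\frac{\E N_0(\chi)}{\E N(\chi)},\qquad
\kappa^*(\tau):=\liminf_{Q\to\infty}\frac{\E N^*_0(\chi)}{\E N(\chi)}\le\kappa(\tau).
\]

\begin{theorem}\label{A}
For every $\Pi$ and every $0<\tau<1$,
\[
\kappa^*(\tau)\ge2-\frac{\theta_\tau}2-\frac1{\sqrt2}\cot\frac{\theta_\tau}{\sqrt2}.
\]
In particular $\kappa^*(\tau)>0.2794>\frac5{18}$ if $\tau$ is small enough.
\end{theorem}

To overcome the second obstacle we go back to Hermite. He counted the real zeros of a polynomial $Z$ by the signature of a form attached to $Y/Z$, where $Y$ is \emph{any} real polynomial \cite{kn}. Weil's form is the case $Y=Z'$. We take for $Y$ a combination of derivatives of arbitrarily high order, as in \cite{conrey,cfklt}. The Dirichlet coefficients of $Y/Z$ are then combinations of generalized von Mangoldt functions, and their mean square has a closed form. The combination can be chosen so that the small integers drop out. The fluctuating part of the form then has a symmetric spectrum, and only half of its mass can do harm.

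\begin{theorem}\label{B}
For every $\Pi$ and every $0<\tau<1$,
\[
\kappa(\tau)\ge(2\theta_\tau-1)\bigg(1-\frac1{\pi-12+8/\theta_\tau}\bigg).
\]
\end{theorem}

\begin{corollary}\label{C}
For every $\Pi$ and every $0<\tau<1$ one has $\displaystyle\kappa(\tau)\ge\frac14\cdot\frac{1-\tau}{1+\tau}$.
\end{corollary}

For comparison, the same range of mean values admits a mollifier of exponent $\delta=\theta_\tau-\frac12$. The bound $\frac23\delta$ of \cite{cfklt} for Levinson's method then reads $\frac19\cdot\frac{1-\tau}{1+\tau}$. We assume neither the Ramanujan conjecture nor that $\Pi$ is self-dual.

\begin{remark}
The linear algebra in Theorem \ref{A} is that of \cite{af}, and the final optimization is that of Montgomery and Taylor \cite{mt}. The new ingredients are Theorem \ref{sieve} and the method of Theorem \ref{B}. Our results are averages over twists. They fall short of a positive proportion for a single $L$-function of degree three, and they do not improve any bound for $\zeta$.
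\end{remark}

\section{Preliminary tools}
Write $s=\sigma+it$, $\e(x)=e^{2\pi ix}$ and
\[
L(s,\Pi)=\sum_{n\ge1}\frac{A(n)}{n^s}=\prod_p\prod_{j=1}^3\Big(1-\frac{\alpha_j(p)}{p^s}\Big)^{-1},\qquad
\frac1{L(s,\Pi)}=\sum_{n\ge1}\frac{\mu_\Pi(n)}{n^s}.
\]
Set $M_p:=\max_j|\alpha_j(p)|$. We use two unconditional facts,
\begin{equation}\label{RS}
M_p\le p^{2/5}\qquad\text{and}\qquad\sum_{p\le x}\frac{|A(p)|^2\log^2p}{p}\sim\frac12\log^2x .
\end{equation}
The first is in \cite{lrs,ms}. The second is in \cite[\S2]{rs}, where the required Hypothesis H is proved for $\GL(3)$. For $p\nmid N_\Pi$ the three parameters are permuted by $\alpha\mapsto1/\bar\alpha$, so at most one of them has modulus greater than $1$. Hence $M_p\le|A(p)|+2$ and
\begin{equation}\label{Mp}
\sum_{p\le x}\frac{M_p^2\log^2p}{p}\ll\log^2x .
\end{equation}

For $\chi$ in our family, $L(s):=L(s,\Pi\times\chi)=\sum A(n)\chi(n)n^{-s}$ is entire and satisfies
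\[
L(s)=\varepsilon_\chi(N_\Pi q^3)^{1/2-s}\prod_{j=1}^3\frac{\Gamma_\R(1-s+\bar\mu_j)}{\Gamma_\R(s+\mu_j)}\;\overline{L(1-\bar s)} .
\]
Here $|\varepsilon_\chi|=1$ and the $\mu_j$ depend only on $\Pi$ and $\chi(-1)$. For bounded $\sigma$ and $T/2\le t\le3T$, write the factor in front of $\overline{L(1-\bar s)}$ as $e^{-2\vartheta(s)}$, with $\vartheta$ holomorphic. Put $Z(s):=e^{\vartheta(s)}L(s)$. The functional equation and Stirling's formula give
\begin{equation}\label{Z}
Z(1-\bar s)=\overline{Z(s)},\qquad\vartheta'(s)=\tfrac12\LL+O(1),\qquad\vartheta^{(j)}(s)\ll_j1\quad(j\ge2).
\end{equation}

For a finitely supported sequence $b$ put $\|b\|^2=\sum|b_n|^2$ and
\[
U(q;b):=\sumstar_{a\bmod q}\Big|\sum_nb_n\e\Big(\frac{an}q\Big)\Big|^2 ,
\]
where the star means $(a,q)=1$. If $b$ is supported in an interval of length $H$, the additive large sieve \cite[Ch. 7]{ik} states that
\begin{equation}\label{addLS}
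\sum_{q\le R}U(q;b)\ll(R^2+H+1)\|b\|^2 .
\end{equation}
Gallagher's hybrid large sieve \cite{gallagher} gives
\begin{equation}\label{hybrid}
\E\int_T^{2T}\Big|\sum_{n\le Q^2T}b_n\chi(n)n^{-it}\Big|^2dt\ll T\|b\|^2 .
\end{equation}

For matrices and operators, $\|\cdot\|$ is the Hilbert--Schmidt norm and $n_+$ is the number of positive eigenvalues. We quote the rank--trace inequality.

\begin{lemma}[{\cite[Lemma 3.2]{af}}]\label{ranktrace}
Let $G_1,G_2$ be Hermitian matrices such that $G_1$ is positive semidefinite of rank at most $n_1$, and $n_+(G_2)\le n_2$. Then
\[
n_1\ge2\tr G_1+4\tr G_2-4n_2-\|G_1+G_2\|^2 .
\]
\end{lemma}

An error is called \emph{negligible} if it is $O(Q^{-100})$.

\section{Constructing a Hermitian form}\label{form}
Choose $T_1\in(T,T+1)$ and $T_2\in(2T-1,2T)$ at distance $\gg1/\LL$ from every ordinate of a zero. Let $\mathcal R$ be the rectangle $1-\sigma_0\le\sigma\le\sigma_0$, $T_1\le t\le T_2$, where $\sigma_0$ is a large constant. Let $P$ be a real odd polynomial with $P(\frac12)=\frac12$. For entire functions $f,g$ define
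\[
F(s):=\frac1{Z(s)}P\Big(\frac1\LL\frac d{ds}\Big)Z(s),\qquad
W(f,g):=\frac1{2\pi i}\oint_{\partial\mathcal R}F(s)f(s)\overline{g(1-\bar s)}\,ds .
\]
By \eqref{Z} we have $F(1-\bar s)=-\overline{F(s)}$, so $W$ is Hermitian.

\subsection{The test functions}
Fix $0<\theta<\theta'<\theta_\tau$, a real function $\phi\in C_c^\infty(0,1)$, and a number $\eta>0$ that is small in terms of $\tau$ and $\theta'$. Put
\[
\ell:=\theta\LL,\qquad X:=e^{\theta'\LL},\qquad z:=Q^\eta .
\]
Let $k$ run over the integers for which $t_k:=2\pi k/\ell$ lies in $[(1+\eta)T,(2-\eta)T]$. Their number is
\begin{equation}\label{K}
K=(1-2\eta)\theta\NN+O(1).
\end{equation}
The functions $e_k(u)=\ell^{-1/2}e^{it_ku}$ are orthonormal in $L^2[0,\ell]$, so they define an isometry $\iota:\mathbb{C}^K\to L^2[0,\ell]$. Set
\[
f_k(s):=\int_0^\ell\phi(u/\ell)e_k(u)e^{-(s-1/2)u}\,du .
\]
Integration by parts gives, for every $A>0$,
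\begin{equation}\label{decay}
f_k(s)\ll_A\ell^{1/2}\max\big(1,e^{(1/2-\sigma)\ell}\big)(1+|t-t_k|)^{-A}.
\end{equation}
Let $G=G(\chi)$ be the $K\times K$ matrix of $W$ on the functions $f_k$.

\subsection{The linear case}
\begin{lemma}\label{linear}
If $P(x)=x$ and $\theta\int\phi^2=1$, then $N_0^*(\chi)\ge4\tr G-\|G\|^2-2N(\chi)$.
\end{lemma}
\begin{proof}
We follow \cite{af}. By the residue theorem,
\[
W(f,f)=\frac1\LL\sum_{\rho\in\mathcal R}m_\rho f(\rho)\overline{f(1-\bar\rho)},
\]
where $m_\rho$ is the multiplicity. Let $G_1$ be the contribution to $G$ of the $n_1$ simple critical zeros in $\mathcal R$, and put $G_2=G-G_1$. On the critical line Bessel's inequality gives $\sum_k|f_k(s)|^2\le\ell\int\phi^2=\LL$. Hence $\tr G_1\le n_1$.

Let $n_2$ be the number of multiple critical zeros in $\mathcal R$ plus the number of pairs $\{\rho,1-\bar\rho\}$ off the line. Each contributes a form with at most one positive square, so $n_+(G_2)\le n_2$. Also $n_1+2n_2\le N(\chi)$. Lemma \ref{ranktrace} now gives
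\[
n_1\ge4\tr G-2\tr G_1-4n_2-\|G\|^2\ge4\tr G-2N(\chi)-\|G\|^2.\qedhere
\]
\end{proof}

\subsection{The general case}
For other $P$ we know nothing about the residues of $F$, but we do not need to.

\begin{lemma}\label{hermite}
For every $P$ one has $N_0(\chi)\ge2n_+(G)-N(\chi)$.
\end{lemma}
\begin{proof}
Require $f$ to vanish to order $\lceil m_\rho/2\rceil$ at each critical zero in $\mathcal R$, and to order $m_\rho$ at each zero in $\mathcal R$ with $\beta>\frac12$. These are at most $\frac12(N(\chi)+N_0(\chi))$ linear conditions. They make $F(s)f(s)\overline{f(1-\bar s)}$ holomorphic in $\mathcal R$, so that $W(f,f)=0$. A subspace on which $W$ is positive definite therefore has dimension at most $\frac12(N(\chi)+N_0(\chi))$.
\end{proof}

\section{Main result for the large sieve}

\begin{theorem}\label{sieve}
Fix $0<\eta<1$ and $A\ge1$, and put $z=Q^\eta$ and $H=Q^{2-\eta}$. Let $b$ be supported in an interval of length $H$, on positive integers $n\le Q^A$ that have no prime factor up to $z$. Then, uniformly in $b$ and in the interval,
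\[
\E\Big|\sum_nb_n\chi(n)\Big|^2\le(1+o(1))\|b\|^2\qquad(Q\to\infty).
\]
\end{theorem}

The sequence supported on $n=1$ shows that the constant $1$ is best possible.

\begin{proof}
Normalize $\|b\|=1$ and put $S(\alpha)=\sum b_n\e(n\alpha)$. We shall write the left-hand side as the integral of $|S|^2$ against a local count of Farey fractions. This count can exceed its mean appreciably only at the edges of the major arcs, and a sifted sequence cannot concentrate there.

\medskip
\emph{Step 1: passing to fractions.} Let $c_q$ be the Ramanujan sum. For $(mn,r)=1$ one checks on prime powers that
\[
\sumstar_{\chi\bmod r}\chi(m)\bar\chi(n)=\sum_{\substack{qc=r\\(q,c)=1}}\frac{\mu(c)}c\frac{\varphi(q)}q\,c_q(m-n).
\]
Writing $b^{(r)}$ for the restriction of $b$ to $(n,r)=1$, we obtain
\begin{equation}\label{tofractions}
\FF\,\E\Big|\sum_nb_n\chi(n)\Big|^2=\sum_{\substack{(q,c)=1\\(qc,N_\Pi)=1}}\frac{\mu(c)}c\frac{\varphi(q)}q\,\Phi\Big(\frac{qc}Q\Big)U(q;b^{(qc)}).
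\end{equation}
We claim that for $1\le R\ll Q$,
\begin{equation}\label{coprime}
\sum_{q\le R}U(q;b-b^{(q)})\ll\frac{R^2}z+H .
\end{equation}
Indeed, $b_n-b_n^{(q)}=-\sum\mu(d)b_n\mathbf 1_{d\mid n}$, where $d>1$ runs over the $O(1)$ divisors of $q$ with no prime factor up to $z$. Moreover $U(q;b\mathbf 1_{d\mid n})\le d\,U(q/d;(b_{dm})_m)$. By \eqref{addLS} the sum in \eqref{coprime} is
\[
\ll\sum_{z<d\le R}\Big(\frac{R^2}d+H+d\Big)\sum_m|b_{dm}|^2 .
\]
Each $n$ in the support of $b$ has $O(1)$ divisors, and the claim follows.

Apply \eqref{coprime} and \eqref{addLS} to $b^{(c)}$. They show that the terms of \eqref{tofractions} with $c>B$ contribute $O(Q^2/B^2+H\log Q)$, where $B$ is a large constant. For $c\le B$ we have $b^{(qc)}=b^{(q)}$. By \eqref{coprime} and Cauchy's inequality we may replace this by $b$ at a cost of $o(Q^2)$. Thus \eqref{tofractions} equals
\begin{equation}\label{omega}
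\sum_q\omega(q)U(q;b)+O\Big(\frac{Q^2}{B^2}\Big)+o(Q^2),\qquad
\omega(q):=\frac{\varphi(q)}q\sum_{\substack{c\le B,\ (q,c)=1\\(qc,N_\Pi)=1}}\frac{\mu(c)}c\,\Phi\Big(\frac{qc}Q\Big).
\end{equation}
Taking the sequence supported on $n=1$, we see that
\[
\FF':=\sum_q\omega(q)\varphi(q)=\FF+O(Q^2/B^2)+o(Q^2).
\]
It therefore suffices to prove, for each fixed large $B$, that
\begin{equation}\label{goal}
\sum_q\omega(q)U(q;b)\le\FF'+o(Q^2).
\end{equation}
From here on implied constants may depend on $B$. The weight $\omega$ is bounded and supported on $q\asymp Q$.

\medskip
\emph{Step 2: the multiplier.} Let $v\in C_c^\infty(\R)$ be real, even and equal to $1$ on $[-1,1]$, and let $\hat v(y)=\int v(x)\e(-xy)\,dx$. The frequencies of $|S|^2$ lie in $[-H,H]$, so
\begin{equation}\label{multiplier}
\sum_q\omega(q)U(q;b)=\int_0^1|S(\alpha)|^2\mathcal K(\alpha)\,d\alpha,\qquad
\mathcal K(\alpha):=H\sum_{\substack{q\ge1,\ a\in\mathbb{Z}\\(a,q)=1}}\omega(q)\,\hat v\Big(H\Big(\frac aq-\alpha\Big)\Big).
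\end{equation}
The fractions are spaced $\gg Q^{-2}$ apart, so $\mathcal K\ll Q^2$. Also $\int_0^1\mathcal K=\FF'$. Consider the lattice
\[
\Lambda_\alpha:=\Big\{(x,y)=\Big(\frac qQ,\frac{H(a-q\alpha)}Q\Big):(q,a)\in\mathbb{Z}^2\Big\},
\]
of covolume $\Delta:=H/Q^2=Q^{-\eta}$. In these coordinates the argument of $\hat v$ is $y/x$. In the maximum norm, the first minimum of $\Lambda_\alpha$ is $\Delta\, m(\alpha)$, where
\[
m(\alpha):=\min_{(r,a)\ne(0,0)}\max\Big(\frac{|r|Q}H,\ Q|r\alpha-a|\Big).
\]
By Minkowski's theorem the second minimum is $\asymp1/m(\alpha)$. Let $C$ be a large constant. We distinguish three cases.

\medskip
\emph{Step 3: the case $m(\alpha)<1/C$.} A shortest vector has $|x|<\Delta$, so it does not occur in $\mathcal K$. Any other primitive vector spans with it an area at least $\Delta$, and so has $|x|+|y|>C$. The vectors that occur have $x\asymp1$, hence $|y/x|\gg C$. The spacing of the fractions and the decay of $\hat v$ give $\mathcal K(\alpha)\ll Q^2/C$.

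\medskip
\emph{Step 4: the case $m(\alpha)>C$.} We show that $\mathcal K(\alpha)=\FF'+o(Q^2)$ when $Q$ and $m(\alpha)$ both tend to infinity.

For each $c\le B$ we have to sum the Schwartz function $\Phi(cx)\hat v(y/x)$ over $\Lambda_\alpha$ with a weight $\prod_pw_p(q,a)$. Here $w_p=0$ if $p\mid(q,acN_\Pi)$, $w_p=1-1/p$ for the other $p\mid q$, and $w_p=1$ if $p\nmid q$. First keep only the primes $p\le Y$, where $Y>BN_\Pi$ is fixed. The weight is then periodic. Both minima of $\Lambda_\alpha$ tend to zero, so $\Delta$ times the sum is a Riemann sum, and its limit does not depend on $\alpha$.

The primes $p>Y$ cause two errors. The first comes from points with $p\mid(q,a)$. In a box of radius $\varrho\ge1$, the line through a shortest vector carries $O(\varrho/(\Delta m(\alpha)))$ nonzero lattice points. The number of points of $p\Lambda_\alpha$ in the box and off this line is $O(\varrho^2/(p^2\Delta))$, because there are none unless $\varrho$ reaches the second minimum of $p\Lambda_\alpha$. Summing over $p>Y$ and over dyadic $\varrho$, the first error is
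\[
\ll\Delta^{-1}\big(m(\alpha)^{-1}+Y^{-1}\big).
\]
The second error comes from the factors $1-1/p$ at primitive points. The fractions with $p\mid q$ are spaced $\gg p/Q^2$ apart, so this error is
\[
\ll\sum_{Y<p\ll Q}\frac1p\Big(\frac1{p\Delta}+1\Big)\ll\frac1{Y\Delta}+\log\log Q .
\]
Since $H/\Delta=Q^2$ and $Y$ is arbitrary, $\mathcal K(\alpha)/Q^2$ tends to a limit independent of $\alpha$. The set where $m(\alpha)\le C$ has measure $O(C^2\Delta)$. Integrating over $\alpha$ therefore shows that $\FF'/Q^2$ has the same limit.

\medskip
\emph{Step 5: the case $1/C\le m(\alpha)\le C$.} Call this set $\mathfrak A$. We show that $\int_{\mathfrak A}|S|^2=o(1)$, using the logarithmic gain of Bombieri and Davenport \cite{bd}. For real $\xi$ put
\[
R_\xi:=\frac1{Q\max(|\xi|,1/H)},\qquad U_\xi(r):=\sumstar_{a\bmod r}\Big|S\Big(\frac ar+\xi\Big)\Big|^2 .
\]
Each $\alpha\in\mathfrak A$ has the form $a/r+\xi$ with $(a,r)=1$ and $r/R_\xi=m(\alpha)$. With $D:=Q^{\eta/4}$ we have
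\begin{equation}\label{two}
\int_{\mathfrak A}|S|^2\le\int_\R\sum_{R_\xi/C\le r\le CR_\xi}U_\xi(r)\,d\xi,
\qquad
\int_\R\sum_{r\le CDR_\xi}U_\xi(r)\,d\xi\le1 .
\end{equation}
The second inequality holds because no $\alpha$ is counted twice. Indeed, two distinct reduced fractions representing it would have a determinant of absolute value at most $2(CD)^2\Delta<1$.

Write $r=r_1r_2$, where the primes of $r_1$ are at most $z$ and those of $r_2$ exceed $z$. All $n$ in the support of $b$ are coprime to $r_1$, so we may expand $\e(a_1n/r_1)$ in characters modulo $r_1$. A character of conductor $f_1$, where $r_1=f_1c$, has Gauss sum of squared modulus $f_1\mu^2(c)\mathbf 1_{(c,f_1)=1}$. It follows that
\[
U_\xi(r)=\sum_{\substack{fc=r,\ (f,c)=1\\p\mid c\Rightarrow p\le z}}\frac{\mu^2(c)}{\varphi(c)}\,U^*_\xi(f),
\]
where, with $f=f_1f_2$ factored in the same way,
\[
U^*_\xi(f):=\frac{f_1}{\varphi(f_1)}\sumstar_{\psi\bmod f_1}\ \sumstar_{a\bmod f_2}\Big|\sum_nb_n\psi(n)\e\Big(\frac{an}{f_2}+n\xi\Big)\Big|^2\ge0 .
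\]
Put $\Sigma_\xi=\sum_{f\le CR_\xi}U_\xi^*(f)$. Since $\sum_{x/C\le c\le Cx}1/\varphi(c)\ll_C1$, the first integrand in \eqref{two} is $\ll_C\Sigma_\xi$. On the other hand $D\le z$ and
\[
\sum_{\substack{c\le D\\(c,f)=1}}\frac{\mu^2(c)}{\varphi(c)}\ge\frac{\varphi(f)}f\log D,
\]
so the second integrand is $\gg\Sigma_\xi\log Q/\log\log Q$. Hence
\[
\int_{\mathfrak A}|S|^2\ll_C\frac{\log\log Q}{\log Q}.
\]

We insert the three cases into \eqref{multiplier}, using $\mathcal K\ll Q^2$ on $\mathfrak A$. Letting first $Q$ and then $C$ tend to infinity proves \eqref{goal}.
\end{proof}

\section{The square-free terms and the mean square of the form}

\subsection{The coefficients}
For any real polynomial $P$ put
\[
a_P(n):=\sum_{d\mid n}A(d)\mu_\Pi\Big(\frac nd\Big)P\Big(\frac12-\frac{\log d}\LL\Big),\qquad
r(h):=P'\big(\tfrac12-h\big),\qquad I(\alpha):=\int_0^\alpha r(h)^2\,dh .
\]
Let $\mathcal S$ be the set of square-free $n$ with $1<n\le X$ and no prime factor up to $z$.

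\begin{lemma}\label{coefficients}
With implied constants independent of $\eta$,
\begin{equation}\label{small}
\sum_{n\le X}\frac{|a_P(n)|^2}n\ll1,\qquad\sum_{\substack{1<n\le X\\n\notin\mathcal S}}\frac{|a_P(n)|^2}n\ll\eta^2+\LL^{-2}.
\end{equation}
If $g\ge0$ is continuous with compact support, then
\begin{equation}\label{density}
\sum_{n\in\mathcal S}\frac{|a_P(n)|^2}n\,g\Big(\frac{\log n}\LL\Big)\le\int_0^\infty g(\alpha)I(\alpha)\,d\alpha+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Let $h_\xi(n)$ be the Dirichlet coefficients of $L(s+\xi/\LL,\Pi)/L(s,\Pi)$. They are multiplicative, and $a_P(n)$ is a fixed linear combination of the derivatives of $h_\xi(n)$ at $\xi=0$. By Cauchy's formula it suffices to prove \eqref{small} for $h_\xi$ with $|\xi|=1$. For $1<p^j\le X$,
\[
h_\xi(p^j)=\sum_{i\le j}A(p^i)\mu_\Pi(p^{j-i})\big(p^{-i\xi/\LL}-1\big)\ll j^3M_p^j\,\frac{\log p}\LL .
\]
Since $M_p^2/p\le p^{-1/5}$, the Euler factor of $\sum|h_\xi(n)|^2/n$ at $p$ is $1+O(M_p^2\log^2p/(p\LL^2))$. In it the terms with $j\ge2$ amount to $O(M_p^2\log^2p/(p^{6/5}\LL^2))$. Both bounds in \eqref{small} now follow from \eqref{Mp}.

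Next let $n=p_1\cdots p_k$ be square-free and put $u_i=\log p_i/\LL$. With $P_0(h)=P(\frac12-h)$ and $\nabla_uf(h)=f(h+u)-f(h)$, we have
\[
a_P(n)=A(n)\,\nabla_{u_1}\cdots\nabla_{u_k}P_0(0).
\]
The last factor vanishes if $k>\deg P$, and otherwise it is a polynomial divisible by $u_1\cdots u_k$. By \eqref{RS}, the measure that puts mass $|A(p)|^2u^2/p$ at $u=\log p/\LL$ converges weakly to $u\,du$ on bounded intervals. Dropping the restrictions on the primes, we see that the left-hand side of \eqref{density} is at most $\int g\,d\lambda+o(1)$, where
\[
\int g\,d\lambda:=\sum_{k\ge1}\frac1{k!}\int_{(0,\infty)^k}\big(\nabla_{u_1}\cdots\nabla_{u_k}P_0(0)\big)^2g(u_1+\cdots+u_k)\prod_{i=1}^k\frac{du_i}{u_i}.
\]
To identify $\lambda$, take $g(\alpha)=e^{-y\alpha}$ with $y>0$. Replace the two copies of $P_0(h)$ by $e^{-ah}$ and $e^{-bh}$, with $a$ and $b$ small. By Frullani's integral the sum becomes
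\[
\exp\bigg(\int_0^\infty(e^{-au}-1)(e^{-bu}-1)e^{-yu}\frac{du}u\bigg)-1
=\frac{(y+a)(y+b)}{y(y+a+b)}-1
=\frac1y\int_0^\infty ab\,e^{-(a+b+y)h}\,dh .
\]
Differentiating in $a$ and $b$ at $0$ gives $\int e^{-y\alpha}\,d\lambda=y^{-1}\int_0^\infty r(h)^2e^{-yh}\,dh$. This is the Laplace transform of $I$, so $d\lambda=I(\alpha)\,d\alpha$.
\end{proof}

\subsection{The matrix}
For a bounded function $\nu$ of compact support put $\check\nu(y)=\frac1{2\pi}\int\nu(t)e^{ity}\,dt$. Let $\TT_\nu$ be the operator on $L^2[0,\ell]$ with kernel $\phi(u'/\ell)\check\nu(u'-u)\phi(u/\ell)$. Then
\begin{equation}\label{entries}
\langle\TT_\nu e_k,e_{k'}\rangle=\frac1{2\pi}\int\nu(t)f_k(\tfrac12+it)\overline{f_{k'}(\tfrac12+it)}\,dt .
\end{equation}
With $\Omega(x):=\int\phi(u)^2\phi(u+x)^2\,du$ we also have
\begin{equation}\label{HS}
\|\TT_\nu\|^2=\ell\int\Omega(y/\ell)|\check\nu(y)|^2\,dy\ll\ell\int|\nu(t)|^2\,dt .
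\end{equation}
Fix a smooth $w$ with $0\le w\le1$, supported in $(1,2)$ and equal to $1$ on $[1+\frac\eta2,2-\frac\eta2]$. Define
\[
\nu_\chi(t):=w\Big(\frac tT\Big)\sum_{n\in\mathcal S}\frac{a_P(n)\chi(n)}{n^{1/2+it}},\qquad\HH:=\TT_{\nu_\chi}+\TT_{\nu_\chi}^* .
\]
We write $\phi^2$ also for the operator of multiplication by $\phi(u/\ell)^2$.

\begin{proposition}\label{matrix}
Let $P$ and $G$ be as in \S\ref{form}. Then
\begin{equation}\label{G}
G=\iota^*(\phi^2+\HH)\iota+E,\qquad\E\|E\|^2\ll(\eta^2+o(1))\NN,
\end{equation}
with an implied constant independent of $\eta$. Moreover
\begin{equation}\label{H}
\E\|\HH\|^2\le\bigg(2\theta\int_0^\theta\Omega\Big(\frac\alpha\theta\Big)I(\alpha)\,d\alpha+o(1)\bigg)\NN .
\end{equation}
The bound \eqref{H} holds for every bounded measurable real $\phi$ supported in $[0,1]$.
\end{proposition}

\begin{proof}
The function $F$ is a polynomial in $Z'/Z$ and its derivatives. On the horizontal sides of $\mathcal R$ it is $O(\LL^{O(1)})$, by the partial fraction expansion of $L'/L$ \cite[Proposition 5.7]{ik} and Cauchy's estimates. These sides are therefore negligible by \eqref{decay}. By the symmetry of $F$, the left side contributes to $G$ the adjoint of what the right side contributes.

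On the right side, Leibniz's rule and \eqref{Z} give
\[
F(s)=\sum_{j\le\deg P}c_j(s)\frac{L^{(j)}(s)}{\LL^jL(s)},\qquad c_j(s)=\frac{P^{(j)}(\frac12)}{j!}+O\Big(\frac1\LL\Big),
\]
with $c_j$ holomorphic. The Dirichlet coefficients of $\LL^{-j}L^{(j)}/L$ are $a_{P_j}(n)\chi(n)\ll n$, where $P_j(x)=(x-\frac12)^j$. By \eqref{decay} the terms with $n>X$ contribute $O(T\ell X^{2-\sigma_0}e^{\sigma_0\ell})$. As $\theta'>\theta$, this is negligible for large $\sigma_0$.

In the remaining terms we move the integration to $\sigma=\frac12$ and insert the factor $w(t/T)$. Both steps have negligible cost, again by \eqref{decay}. In view of \eqref{entries}, $G$ differs negligibly from $\iota^*\TT_\nu\iota$, where
\[
\nu(t)=2w\Big(\frac tT\Big)\real\sum_jc_j(\tfrac12+it)\sum_{n\le X}\frac{a_{P_j}(n)\chi(n)}{n^{1/2+it}} .
\]
Now $\sum_jP^{(j)}(\frac12)a_{P_j}/j!=a_P$ and $a_P(1)=\frac12$. Hence $\nu(t)=w(t/T)+2\real\nu_\chi(t)+\nu_1(t)$, where \eqref{hybrid} and \eqref{small} give
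\[
\E\int|\nu_1(t)|^2\,dt\ll(\eta^2+\LL^{-2})T .
\]
By \eqref{entries}, \eqref{decay} and Plancherel's formula, the term $w(t/T)$ contributes $\iota^*\phi^2\iota$ up to a negligible error. Together with \eqref{HS} this proves \eqref{G}.

For \eqref{H} we start from
\[
\check\nu_\chi(y)=\sum_{n\in\mathcal S}\frac{a_P(n)\chi(n)}{\sqrt n}\,T\check w\big(T(y-\log n)\big).
\]
The terms with $|y-\log n|>Q^\eta/T$ are negligible. In particular $\check\nu_\chi(y)$ is negligible for $y<\frac12\log z$. Thus $\TT_{\nu_\chi}$ and its adjoint are orthogonal up to a negligible error.

For each $y$ the remaining $n$ lie in an interval of length $O(XQ^\eta/T)$. This is less than $Q^{2-\eta}$, because $\theta'<\theta_\tau$ and $\eta$ is small. Theorem \ref{sieve} therefore gives, up to a negligible error,
\[
\E|\check\nu_\chi(y)|^2\le(1+o(1))\sum_{n\in\mathcal S}\frac{|a_P(n)|^2}n\,T^2\big|\check w\big(T(y-\log n)\big)\big|^2 .
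\]
The function $\Omega$ is continuous, and $\int T^2|\check w(Ty)|^2\,dy\le T/2\pi$. Since $\ell T/2\pi=\theta\NN$, the bound \eqref{H} follows from \eqref{HS} and \eqref{density}.
\end{proof}

\section{Specializing the polynomial: the linear case}\label{sectionlinear}
We prove Theorem \ref{A}. Take $P(x)=x$, so that $I(\alpha)=\alpha$, and suppose that $\theta\int\phi^2=1$. The matrix $M:=\iota^*\phi^2\iota$ satisfies
\[
\tr M=K\int\phi^2,\qquad\|M\|^2\le K\int\phi^4 .
\]

We first dispose of the cross terms. Let $J=\iota\iota^*$, and let $g$ be either $1$ or $\phi^2$. In the basis $(e_k)_{k\in\mathbb{Z}}$, multiplication by $g$ is convolution with a fixed rapidly decreasing sequence, while $J$ projects onto an interval of indices. Hence $\|JgJ-gJ\|\ll1$.

The kernel of $\HH$ is negligible unless $c\le|u'-u|/\ell\le1-c$, for some $c=c(\eta,\phi)>0$. In that region the kernel of $J$ is a geometric sum of size $O(1/\ell)$. By Cauchy's inequality $\tr(JgJ\HH)\ll\|\HH\|+1$. In other words,
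\[
\tr(\iota^*\HH\iota)\ll\|\HH\|+1,\qquad\tr(M\iota^*\HH\iota)\ll\|\HH\|+1 .
\]
By \eqref{H} both are $o(\NN)$ on average.

By \eqref{G} and Cauchy's inequality, the term $E$ changes $\E(4\tr G-\|G\|^2)$ by $O((\eta+o(1))\NN)$. We combine Lemma \ref{linear}, \eqref{K} and \eqref{H}, and then let $\eta\to0$. With $\psi(x):=\phi(x/\theta)^2$, so that $\int_0^\theta\psi=1$, the result is
\begin{equation}\label{variational}
\kappa^*(\tau)\ge2-\int_0^\theta\psi(x)^2\,dx-\int_0^\theta\!\!\int_0^\theta|x-y|\,\psi(x)\psi(y)\,dx\,dy .
\end{equation}
By approximation this holds with $\theta=\theta_\tau$ and with any continuous $\psi\ge0$ on $[0,\theta]$ of integral $1$. Constant $\psi$ gives \eqref{flat}.

Now take
\[
\psi(x)=\frac{\cos\big(\sqrt2(x-\theta/2)\big)}{\sqrt2\sin(\theta/\sqrt2)} .
\]
The function $\psi(x)+\int_0^\theta|x-y|\psi(y)\,dy$ has second derivative $\psi''+2\psi=0$ and is symmetric about $\theta/2$, so it is constant. Its value at $\theta/2$ is $\frac\theta2+\frac1{\sqrt2}\cot\frac\theta{\sqrt2}$. Integrating it against $\psi$ and using \eqref{variational} proves Theorem \ref{A}. \qed

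\section{The general case}
We prove Theorem \ref{B}. The conditions on $P$ say precisely that $r$ is a real polynomial with
\begin{equation}\label{r}
r(1-h)=r(h),\qquad\int_0^1r(h)\,dh=1 .
\end{equation}

\subsection{Counting the positive eigenvalues}
Take $0\le\phi\le1$ with $\phi=1$ on $[\eta_1,1-\eta_1]$, where $\eta_1>0$ is small. Then $\|\iota^*\phi^2\iota-1\|^2\le2\eta_1K$. Also $\Omega(x)\le1-x$ on $[0,1]$, so \eqref{H} gives
\begin{equation}\label{loss}
\E\|\HH\|^2\le(2\mathcal M(r)+o(1))\NN,\qquad\mathcal M(r):=\frac12\int_0^{\theta_\tau}(\theta_\tau-h)^2r(h)^2\,dh .
\end{equation}

Split $L^2[0,\ell]=L^2[0,\ell/2]\oplus L^2[\ell/2,\ell]$. Write $\HH=\HH_1+\HH_2$, where $\HH_1$ consists of the two off-diagonal blocks and $\HH_2$ of the two diagonal blocks. Each diagonal block is the operator $\HH$ formed with the restriction of $\phi$ to one half of $[0,1]$. The corresponding $\Omega$ vanishes for $x>\frac12$ and is at most $\frac12$. Hence \eqref{H} gives
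\begin{equation}\label{H2}
\E\|\HH_2\|^2\le\big(I(\theta_\tau/2)+o(1)\big)\NN .
\end{equation}

Conjugation by $1\oplus(-1)$ takes $\HH_1$ to $-\HH_1$, so the spectrum of $\HH_1$ is symmetric. Fix $0<\epsilon<1$. The number of eigenvalues of $\HH_1$ that are at most $-(1-\epsilon)$ does not exceed $\|\HH\|^2/(2(1-\epsilon)^2)$. By the minimax principle the same bound holds for $\iota^*\HH_1\iota$.

By \eqref{G} we may write
\[
G=1+\iota^*\HH_1\iota+E',\qquad E':=(\iota^*\phi^2\iota-1)+\iota^*\HH_2\iota+E .
\]
The matrix $E'$ has at most $\|E'\|^2/\epsilon^2$ eigenvalues that are at most $-\epsilon$. On the orthogonal complement of the two sets of eigenvectors just counted, $G$ is positive definite. Therefore
\[
n_+(G)\ge K-\frac{\|\HH\|^2}{2(1-\epsilon)^2}-\frac{\|E'\|^2}{\epsilon^2}.
\]
We average this and use Lemma \ref{hermite} with \eqref{K}, \eqref{G}, \eqref{loss} and \eqref{H2}. Then we let $\eta\to0$, $\eta_1\to0$ and $\theta\to\theta_\tau$, in this order. This yields
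\begin{equation}\label{general}
\kappa(\tau)\ge2\theta_\tau-1-\frac{2\mathcal M(r)}{(1-\epsilon)^2}-\frac6{\epsilon^2}\int_0^{\theta_\tau/2}r(h)^2\,dh .
\end{equation}

\subsection{Choosing the polynomial}
From now on write $\theta=\theta_\tau$. The right-hand side of \eqref{general} is continuous in $r\in L^2[0,1]$. So \eqref{general} holds for every real $r\in L^2[0,1]$ satisfying \eqref{r}. We take $r$ supported in $[\frac\theta2,1-\frac\theta2]$, which removes the last term, and let $\epsilon\to0$. Thus
\[
\kappa(\tau)\ge2\theta-1-2\mathcal M(r).
\]

Put $\delta=\theta-\frac12$, $x=h-\frac12$ and $x_0=\frac12(1-\theta)$. Since $\theta<\frac23$ we have $\delta<x_0$. By the symmetry of $r$,
\[
\mathcal M(r)=\int_{-x_0}^{x_0}\Upsilon(x)\,r(\tfrac12+x)^2\,dx,\qquad
\Upsilon(x):=\begin{cases}\frac12(\delta^2+x^2),&|x|\le\delta,\\[2pt]\frac14(\delta+|x|)^2,&|x|>\delta.\end{cases}
\]
We choose $r(\frac12+x)$ proportional to $1/\Upsilon(x)$ on $[-x_0,x_0]$. As $\delta+x_0=\theta/2$, this gives
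\[
\frac1{\mathcal M(r)}=\int_{-x_0}^{x_0}\frac{dx}{\Upsilon(x)}=\frac\pi\delta+\frac4\delta-\frac{16}\theta=\frac1\delta\Big(\pi-12+\frac8\theta\Big).
\]
Theorem \ref{B} follows. \qed

\section{Numerical aspects}
The two theorems give the following lower bounds, rounded down.
\[
\begin{array}{c|ccccc}
\tau&\to0&1/10&1/4&1/2&3/4\\\hline
\theta_\tau&2/3&7/11&3/5&5/9&11/21\\
\text{Theorem \ref{A}, for }\kappa^*&0.2794&0.2179&0.1345&0.0157&\text{none}\\
\text{Theorem \ref{B}, for }\kappa&0.2272&0.1992&0.1553&0.0910&0.0401
\end{array}
\]
The first entry for Theorem \ref{A} is $\frac53-\frac1{\sqrt2}\cot\frac{\sqrt2}3=0.27945\ldots$. As $\delta=\theta_\tau-\frac12\to0$, the bound of Theorem \ref{B} is asymptotic to $2\frac{\pi+3}{\pi+4}\delta=1.719\ldots\delta$.

\begin{proof}[Proof of Corollary \ref{C}]
With $\theta=\theta_\tau$, the claim is that $\kappa(\tau)\ge\frac34(2\theta-1)$. If $\theta\le0.62$, then $\pi-12+8/\theta>4$ and Theorem \ref{B} applies. If $0.62\le\theta\le\frac23$, we use the bound \eqref{flat}, which was proved in \S\ref{sectionlinear}. The difference
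\[
2-\frac1\theta-\frac\theta3-\frac34(2\theta-1)=\frac{11}4-\frac1\theta-\frac{11\theta}6
\]
is concave, and it is positive at both $\theta=0.62$ and $\theta=\frac23$.
\end{proof}

\section{Further remarks and future work}
We close with some questions that this work leaves open.
\begin{enumerate}
\item For Dirichlet twists in degree $d$ the exponent is $(2+\tau)/(d+d\tau)$, which is less than $\frac12$ when $d\ge4$. Degree three is thus the last case to which Lemma \ref{hermite} applies. Can a positive proportion be obtained in degree four?
\item The matrix $G$ has size less than $\theta_\tau\NN$, so Lemma \ref{hermite} cannot give more than $2\theta_\tau-1$. Corollary \ref{C} attains three quarters of this. As $\tau\to0$ the ceiling is one third. How close can one come by using the linear form and the general form together?
\item Theorem \ref{B} detects zeros of odd order. It would be desirable to show that a positive proportion of them are simple for every $\tau<1$.
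\item The average over characters enters only through \eqref{hybrid} and Theorem \ref{sieve}. An analogue of Theorem \ref{sieve} for a family of modular forms, in a range beyond the square root of the conductor, should give similar results for Rankin--Selberg convolutions.
\end{enumerate}

\end{document}
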